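\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\IN}{\mathbf{1}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}

\title[Global well-posedness for the relativistic Landau equation]{Global Well-Posedness for the Homogeneous Relativistic Landau Equation with Coulomb Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the spatially homogeneous relativistic Landau equation has a global solution, bounded and classical at positive times, for every initial density of finite mass, energy and entropy. We also prove that weak solutions with $(p^0)^{-1}F\in L^1([0,T];L^\infty)$ are unique, and that our solution lies in this class when the initial density is in $L^\sigma$ for some $\sigma>3/2$. Strain and Wang \cite{SW} had obtained uniqueness conditionally on $(p^0)^7F\in L^1([0,T];L^\infty)$.
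\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Landau equation describes Coulomb collisions in a dilute plasma. Its special relativistic version, needed when the plasma is hot, is due to Beliaev and Budker \cite{BB}. For a spatially homogeneous density $F_t(p)$ of momenta $p\in\R^3$ it reads
\begin{equation}\label{eq}
\partial_tF=\mathcal C(F,F),\qquad
\mathcal C(f,f)=\frac12\nabla_p\cdot\int\Phi(p,q)(\nabla_p-\nabla_q)[f(p)f(q)]\ud q .
\end{equation}
With $p^0=\sqrt{1+|p|^2}$ and $\rho=p^0q^0-p\cdot q-1$, the kernel is $\Phi=\Lambda S$, where
\begin{gather*}
\Lambda=\frac{(\rho+1)^2}{p^0q^0}\big(\rho(\rho+2)\big)^{-3/2},\\
S=\rho(\rho+2)\,Id-(p-q)\otimes(p-q)+\rho\,(p\otimes q+q\otimes p).
\end{gather*}

Strain and Wang \cite{SW} proved uniqueness and stability for weak solutions of \eqref{eq} such that $(p^0)^7F\in L^1([0,T];L^\infty\cap L^1)$. Whether large data give rise to globally bounded solutions was left open. In this article we show that they do, and we replace the weight $(p^0)^7$ by $(p^0)^{-1}$. The outcome is Theorem \ref{main}, which gives global well-posedness with no smallness or symmetry assumption and no moment beyond the energy.

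For the non-relativistic equation, blow-up was excluded by Guillen and Silvestre \cite{GS}, who showed that the Fisher information decreases. Their proof relies on Euclidean symmetries which \eqref{eq} lacks: the mass shell is curved, and the factor $1/(p^0q^0)$ is not Lorentz invariant. We use a weighted hyperbolic Fisher information. We do not show that it is monotone. We show that its growth is controlled by the entropy dissipation, and this is enough.

\subsection{The literature}
The linearized relativistic operator was analyzed by Lemou \cite{Le}. Global classical solutions near equilibrium were constructed by Strain and Guo \cite{SG} and by Yang and Yu \cite{YY}, among others. For large homogeneous data, Strain and Taskovi\'c \cite{ST} proved an entropy dissipation estimate and the existence of weak solutions, without an $L^\infty$ bound. Henderson, Snelson, Tarfulea and Taskovi\'c \cite{HSTT} obtained decay and regularity estimates of all orders, also in the inhomogeneous case, for classical solutions that are assumed to be bounded. To our knowledge, \cite{SW,ST,HSTT} are the strongest previous large data results for \eqref{eq}.

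Much more is known for the non-relativistic equation. Fournier \cite{Fo}, building on Fournier and Gu\'erin \cite{FG}, proved uniqueness in $L^1_tL^\infty$ by a coupling method. Caja-Lopez \cite{CL} extended the method to a class of kernels with Euclidean Lipschitz bounds. The theorem of \cite{GS} was extended to rough data by Golding, Gualdani and Loher \cite{GGL}, by Ji \cite{Ji2}, and by Desvillettes, Golding, Gualdani and Loher \cite{DGGL}. Xu \cite{Xu} used a weighted Fisher information to obtain an a priori $L^\infty$ bound that depends only on the mass, energy and entropy. Fisher information methods have also been applied to the fuzzy Landau equation \cite{GGPTZ} and to homoenergetic solutions \cite{CGN}, where monotonicity can fail.

\subsection{Notations}
We write $A\lesssim B$ if $A\le CB$, and $A\approx B$ if also $B\lesssim A$. Constants are universal unless stated otherwise. Let $\mathcal P_k$ be the set of probability measures on $\R^3$ with a finite moment of order $k$, and let $\mathcal W_2$ be the quadratic Wasserstein distance.

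For four-vectors $V=(V^0,\bar V)$ set $\langle V,W\rangle=-V^0W^0+\bar V\cdot\bar W$. We identify $p$ with the point $P=(p^0,p)$ of the hyperbolic space $\HH=\{\langle P,P\rangle=-1,\ P^0>0\}$, whose distance is denoted by $d$. Throughout,
\[
r=d(p,q),\qquad s=r/2,\qquad \beta=(p^0q^0)^{-1},\qquad a=(\rho+2)\Lambda .
\]
Then $\rho=\cosh r-1=2\sinh^2s$ and $a\approx\beta\coth^3r$. Moreover
\begin{equation}\label{rho}
\beta\cosh r\le2,\qquad e^{-r}\le\frac{p^0}{q^0}\le e^r,\qquad \frac{\beta}{2}|p-q|^2\le\rho\le\frac12|p-q|^2 ;
\end{equation}
the last two inequalities are from \cite{GlS}. The volume of $\HH$ is $\ud\mu=\ud p/p^0$, which equals $\sinh^2r\ud r\ud\omega$ in polar coordinates about any point. An orthonormal basis $(V_j)$ of the tangent space at $P$ satisfies
\begin{equation}\label{basis}
\sum_j\bar V_j\otimes\bar V_j=Id+p\otimes p,\qquad |\bar V_j|\le p^0,\qquad |V_j^0|\le p^0 .
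\end{equation}

For a probability density $f$ let $E(f)=\int p^0f$ and $H(f)=\int f\log f$. We use the usual Fisher information $I$ and a relativistic variant $I_*$:
\[
I(f)=\int\frac{|\nabla f|^2}{f},\qquad I_*(f)=\int\frac{M\nabla f\cdot\nabla f}{f},\qquad M(p)=\frac{Id+p\otimes p}{(p^0)^2}.
\]
Since $(p^0)^{-2}Id\le M\le Id$, we have $I_*\le I$. We also put $\gamma(f)=1+\|f/p^0\|_{L^\infty}$.

Two probability measures will be compared through the transport cost
\[
\mathcal D(f,\tilde f)=\inf_R\int\chi(\rho(p,\tilde p))\,R(\mathrm dp,\mathrm d\tilde p),\qquad \chi(\rho)=1-(1-2\rho)_+^3,
\]
where $R$ runs over their couplings. The function $\chi$ is $C^2$, concave and nondecreasing. We have $\chi(\rho)\approx\min(d,1)^2$, and $\chi'(\rho)=0$ when $d\ge1$. Finally, let $\Psi(x)=x(1-\log x)$ on $[0,1]$ and $\Psi=1$ on $[1,\infty)$. This function is also concave and nondecreasing.

\subsection{Weak solutions and the regularized equation}
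By \cite[Lemma 3]{SG},
\begin{equation}\label{div}
\nabla_q\cdot\Phi=2\Lambda\big((\rho+1)p-q\big),\qquad B:=\tfrac12(\nabla_p-\nabla_q)\cdot\Phi=a\,(q-p).
\end{equation}
Set $L\varphi(p,q)=\frac12\Phi(p,q):\nabla^2\varphi(p)+B(p,q)\cdot\nabla\varphi(p)$.

\begin{definition}\label{weak}
A weak solution of \eqref{eq} on $[0,T]$ is a narrowly continuous curve $(F_t)$ in $\mathcal P_1$, with bounded energy and with a density for almost every $t$, such that
\begin{equation}\label{integrable}
\int_0^T\!\!\iint(|\Phi|+|B|)F_t(p)F_t(q)\ud p\ud q\ud t<\infty
\end{equation}
and, for all $\varphi\in C^2_b$ and $t\in[0,T]$,
\begin{equation}\label{wf}
\int\varphi F_t=\int\varphi F_0+\int_0^t\!\!\iint L\varphi(p,q)F_{t'}(p)F_{t'}(q)\ud p\ud q\ud t' .
\end{equation}
\end{definition}

Our uniqueness class is given by the condition
\begin{equation}\label{U}
\int_0^T\|F_t/p^0\|_{L^\infty}\ud t<\infty .
\end{equation}
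For a curve with bounded energy, \eqref{U} implies \eqref{integrable}, by Lemma \ref{int1}. The weak solutions of \cite{SW} belong to $L^1([0,T];L^\infty)$ by definition, so they all lie in this class.

Let $A[f]$, $b[f]$ and $\Gamma[f]$ be the integrals of $\Phi$, $B$ and $\nabla_q\cdot\Phi$ against $f(q)\ud q$. Then
\begin{equation}\label{forms}
\mathcal C(f,f)=\tfrac12\partial_{ij}(A^{ij}[f]f)-\nabla\cdot(b[f]f)=\tfrac12\nabla\cdot\big(A[f]\nabla f+\Gamma[f]f\big).
\end{equation}
We call a solution \emph{classical} if it is $C^1$ in $t$ and $C^\infty$ in $p$, and satisfies \eqref{eq} pointwise in the form \eqref{forms}.

For $0<\eps\le1$ let $m_\eps=(\rho/(\rho+\eps))^{3/2}$. The kernel $\Phi_\eps=m_\eps\Phi$ is smooth, and $\Phi\ge\Phi_\eps\ge\Phi_1$. A subscript $\eps$ indicates that $\Phi$ is replaced by $\Phi_\eps$, and $a_\eps=m_\eps a$. The regularized equation is
\begin{equation}\label{reg}
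\partial_tf=\mathcal C_\eps(f,f)+\eps\Delta f .
\end{equation}
A solution of \eqref{reg} is \emph{regular} if it has mass one and $e^{p^0}f$ has a positive lower bound and belongs to $C^1([0,T];C^k_b)$ for every $k$.

\subsection{Main results}
The following two inequalities are the core of the article.

\begin{proposition}[Main differential inequality]\label{fisher}
There is a universal constant $C$ such that, for $0<\eps\le 1$, every regular solution of \eqref{reg} satisfies
\[
\ddt I_*(f_t)\le C\,I(f_t)\big(1+I_*(f_t)\big).
\]
\end{proposition}

\begin{proposition}[Main integral inequality]\label{coupling}
Let $F$ and $\tilde F$ be weak solutions satisfying \eqref{U}, and let $\gamma_t=\gamma(F_t)+\gamma(\tilde F_t)$. There is a continuous $\psi:[0,T]\to[0,1]$ such that
\[
\mathcal D(F_t,\tilde F_t)\le\psi(t)\le\mathcal D(F_0,\tilde F_0)+C\int_0^t\gamma_{t'}\Psi(\psi(t'))\ud t' .
\]
\end{proposition}

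\begin{theorem}[Main Theorem]\label{main}
(i) Each $F_0\in\mathcal P_1$ is the initial value of at most one weak solution satisfying \eqref{U}. More precisely, with the notation of Proposition \ref{coupling},
\begin{equation}\label{stab}
\mathcal D(F_t,\tilde F_t)\le e\,\mathcal D(F_0,\tilde F_0)^{\exp(-C\int_0^t\gamma_{t'}\ud t')}.
\end{equation}

(ii) Let $F$ and $F^n$ be weak solutions with data in $\mathcal P_2$, for which the integral in \eqref{U} is bounded uniformly in $n$. If $\mathcal W_2(F_0^n,F_0)\to0$, then $\sup_{t\le T}\mathcal W_2(F^n_t,F_t)\to0$.

(iii) Let $F_0$ be a probability density with $E(F_0)\le\mathcal E$ and $H(F_0)\le\mathcal H$. There is a weak solution on $[0,\infty)$ starting from $F_0$ which conserves momentum and energy and is classical for $t>0$. With $C=C(\mathcal E,\mathcal H)$, it satisfies
\begin{equation}\label{bounds}
I_*(F_t)\le C(1+t^{-1}),\qquad\|F_t\|_{L^\infty}\le C(1+t^{-6})\qquad\text{for all }t>0 .
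\end{equation}

(iv) If $F_0\in\mathcal P_1\cap L^\sigma$ with $3/2<\sigma\le\infty$, this solution also satisfies
\begin{equation}\label{bounds2}
\|F_t\|_{L^\infty}\le C(1+t^{-3/(2\sigma)})\qquad\text{for all }t>0,
\end{equation}
where $C$ depends only on $\sigma$, $E(F_0)$ and $\|F_0\|_{L^\sigma}$. Hence for every $T$ there is exactly one weak solution starting from $F_0$ and satisfying \eqref{U}.
\end{theorem}

Parts (i) and (ii) contain the main theorem of \cite{SW}. Part (iv) covers all the data of the uniqueness statement in \cite{SW}, and shows that their solutions exist and are uniformly bounded on $[0,\infty)\times\R^3$. We do not claim uniqueness outside the class \eqref{U}, and we do not know whether the solution in (iii) always satisfies \eqref{U} near $t=0$.

\subsection{A summary of the argument}\leavevmode

\noindent$\bullet$ As in \cite{GS}, we lift the collision operator to a linear operator acting on $f(p)f(q)$. In the center of momentum frame it is a multiple of a spherical Laplacian.

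\noindent$\bullet$ Near $p=q$ the derivative of $I_*$ contains terms with the non-integrable weight $|p-q|^{-3}$. Since $M$ is conformal to the inverse metric of $\HH$, these terms have the same form as in \cite{GS}, and the inequality on the sphere proved there gives them a sign. The errors caused by the curvature and by the weights are one order smaller, so Hardy's inequality bounds them by $I\,I_*$. The factor $(p^0)^{-2}$ in $M$ lets us bound the remaining region by $I$.

\noindent$\bullet$ The entropy dissipation controls $\int I\ud t$, as in \cite{ST}. This closes the Gronwall argument. Since $I_*\le I$, it also supplies a time from which to start, in the spirit of \cite{Ji2,DGGL}.

\noindent$\bullet$ For uniqueness we follow the coupling scheme of \cite{Fo,FG,SW}. The gain in the weight comes from using a hyperbolic cost and estimating the coefficients in the rest frame of one particle.

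\section{Geometric and stochastic representation}\label{s:rep}

\subsection{Decomposition of the kernel $\Phi$}
For $p\ne q$ there is a positively oriented orthonormal frame $(E_0,E_1,E_2,E_3)$ of Minkowski space, with $E_0\in\HH$, such that
\[
P=\cosh s\,E_0+\sinh s\,E_3,\qquad Q=\cosh s\,E_0-\sinh s\,E_3 .
\]
It is unique up to a rotation of $(E_1,E_2)$. We identify frames with elements of $SO^+(1,3)$, and we regard functions of $(p,q)$ as functions on $(0,\infty)\times SO^+(1,3)$. Define left invariant vector fields $J_i$ (rotations) and $K_i$ (boosts) by
\[
J_iE_0=0,\quad J_iE_j=\epsilon_{ijk}E_k,\qquad K_iE_0=E_i,\quad K_iE_j=\delta_{ij}E_0,
\]
where $i,j,k\in\{1,2,3\}$. They commute with $\partial_s$, and
\begin{equation}\label{comm}
[J_i,J_j]=\epsilon_{ijk}J_k,\qquad[J_i,K_j]=\epsilon_{ijk}K_k .
\end{equation}
The field $J_3$ annihilates every function of $(p,q)$. Set
\begin{gather*}
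X_1^\pm=\frac12\Big(\frac{K_1}{\cosh s}\pm\frac{J_2}{\sinh s}\Big),\qquad
X_2^\pm=\frac12\Big(\frac{K_2}{\cosh s}\mp\frac{J_1}{\sinh s}\Big),\\
X_3^\pm=\frac12(K_3\pm\partial_s).
\end{gather*}
Then $X_j^+Q=0$, while $(X_j^+P)_j=(E_1,E_2,\sinh s\,E_0+\cosh s\,E_3)$ is an orthonormal basis at $P$. Likewise $X_j^-P=0$, and $(X_j^-Q)_j$ is an orthonormal basis at $Q$.

An \emph{orbit} is the set of all frames with given $s$ and $E_0$. It is a copy of $SO(3)$, to which the $J_i$ are tangent. Let $\Av$ denote the average over orbits, so that $\Av(J_i\phi)=0$ for every smooth $\phi$. The measure $\ud\mu\ud\mu$ is Lorentz invariant. It is therefore the image of the product of a measure in $s$ and the Haar measure, and we identify it with this product. Now
\[
a_\eps\ud p\ud q=\alpha_\eps\ud\mu\ud\mu,\qquad\alpha_\eps=\frac{(\rho+1)^2}{(\rho+\eps)^{3/2}(\rho+2)^{1/2}},
\]
and $\alpha_\eps$ depends only on $s$. Consequently
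\begin{equation}\label{av}
\iint\phi\,a_\eps\ud p\ud q=\iint\Av(\phi)\,a_\eps\ud p\ud q .
\end{equation}

\begin{proposition}\label{decomp}
For $p\ne q$ and $0\le\eps\le1$ (with $m_0=1$),
\begin{gather}
\Phi=a\rho\,(\bar E_1\otimes\bar E_1+\bar E_2\otimes\bar E_2),\label{phi}\\
\mathcal L_\eps:=\tfrac12(\nabla_p-\nabla_q)\cdot\Phi_\eps(\nabla_p-\nabla_q)=a_\eps\sum_iJ_i^2,\label{lift}\\
p^0q^0=\cosh^2s\,\big(1+(E_1^0)^2+(E_2^0)^2\big)+(E_3^0)^2 .\label{size}
\end{gather}
\end{proposition}

\begin{proof}
The matrix $S$ is the spatial block of the tensor
\[
\sinh^2r\,\mathrm{diag}(-1,1,1,1)-P\otimes P-Q\otimes Q+\cosh r\,(P\otimes Q+Q\otimes P).
\]
As a linear map of Minkowski space, this tensor annihilates $P$ and $Q$, and it is multiplication by $\sinh^2r$ on their orthogonal complement. Since $\Lambda\sinh^2r=a\rho$, we get \eqref{phi}.

On functions of $(p,q)$, the fields $J_2$ and $-J_1$ act as $\sinh s\,\bar E_l\cdot(\nabla_p-\nabla_q)$ with $l=1$ and $l=2$. So the Dirichlet form of $\mathcal L_\eps$ is $\sum_i\iint J_i\phi\,J_i\tilde\phi\,a_\eps\ud p\ud q$, and \eqref{av} gives \eqref{lift}.

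For \eqref{size}, insert $(E_0^0)^2=1+\sum_j(E_j^0)^2$ into $p^0q^0=\cosh^2s\,(E_0^0)^2-\sinh^2s\,(E_3^0)^2$.
\end{proof}

By \eqref{phi}, $\Phi\nabla_p\rho=\Phi\nabla_q\rho=0$. Thus $B_\eps=m_\eps B$ and $\nabla_q\cdot\Phi_\eps=m_\eps\nabla_q\cdot\Phi$. Also, $\mathcal L_0=L$ on functions of $p$, and $\sum_iJ_i^2E_3=-2E_3$. Hence, componentwise,
\begin{equation}\label{LP}
LP=\mathbf B:=a\,(Q-P).
\end{equation}
By a cutoff and \eqref{integrable}, the identity \eqref{wf} extends to all $\varphi\in C^2$ with bounded first and second derivatives. As $\mathbf B$ is antisymmetric in $(p,q)$, every weak solution conserves momentum and energy.

\subsection{Stochastic representation}\label{s:sde}
Let $(e_k)$ be the standard basis of $\R^3$. The vectors $V_k(P)=(p_k,\,e_k+p_kp/(1+p^0))$ form an orthonormal basis at $P$. Define
\[
n=\frac{Q-\cosh r\,P}{\sinh r},\qquad\Sigma_k(p,q)=\sqrt{a\rho}\,\big(V_k-\langle V_k,n\rangle n\big).
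\]
Here $n$ is the unit tangent vector at $P$ that points to $Q$. By \eqref{phi}, $\sum_k\bar\Sigma_k\otimes\bar\Sigma_k=\Phi$. We set $\Sigma_k$ and $\mathbf B$ equal to zero when $p=q$.

Let $F$ and $\tilde F$ be weak solutions satisfying \eqref{U}. Optimal couplings for $\mathcal D(F_t,\tilde F_t)$ can be chosen measurably in $t$ \cite[Corollary 5.22]{Vi}. We realize them as the laws of jointly measurable maps $\vartheta\mapsto(q_t(\vartheta),\tilde q_t(\vartheta))$ on $(0,1)$. With three independent white noises $W_k$ on $[0,T]\times(0,1)$, consider
\begin{equation}\label{sde}
\begin{split}
\mathrm dp_t&=\sum_k\int_0^1\bar\Sigma_k(p_t,q_t(\vartheta))\,W_k(\mathrm dt,\mathrm d\vartheta)+b[F_t](p_t)\ud t,\\
\mathrm d\tilde p_t&=\sum_k\int_0^1\bar\Sigma_k(\tilde p_t,\tilde q_t(\vartheta))\,W_k(\mathrm dt,\mathrm d\vartheta)+b[\tilde F_t](\tilde p_t)\ud t .
\end{split}
\end{equation}

\subsection{Outline of the rest of the article}
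Sections \ref{s:coef} and \ref{s:int} contain the pointwise and integral estimates of the coefficients. Propositions \ref{fisher} and \ref{coupling} are proved in Sections \ref{s:fisher} and \ref{s:coupling}. In Section \ref{s:reg} we solve \eqref{reg} and bound its solutions uniformly in $\eps$. Section \ref{s:main} proves Theorem \ref{main}.

\section{Estimates of the coefficients}\label{s:coef}

\begin{lemma}[Estimates of $\Phi$ and $B$]\label{pw}
We have
\begin{gather*}
|\Phi|+|B|\min(1,|p-q|)\lesssim\coth r\lesssim1+\frac{p^0}{|p-q|},\\
|B|\lesssim1+\frac{\IN_{r\le1}}{p^0r^2}\lesssim1+\frac{p^0}{|p-q|^2}.
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{size}, $|\bar E_l|^2=1+(E_l^0)^2\le p^0q^0/\cosh^2s$ for $l=1,2$. Since $a\rho=\beta\cosh r\coth r$, \eqref{phi} gives $|\Phi|\lesssim\coth r$. If $r\ge1$, then $|B|\lesssim\beta|p-q|\le2$. If $r\le1$, then $p^0\approx q^0$, $a\approx\beta r^{-3}$ and $|p-q|\lesssim p^0r$ by \eqref{rho}. The remaining bounds follow.
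\end{proof}

\begin{lemma}[Mixed divergence]\label{mixed}
We have $\sum_{i,j}\partial_{p_i}\partial_{q_j}\Phi^{ij}_\eps=\beta\kappa_\eps(r)$, where $\kappa_\eps\ge0$. Uniformly in $\eps\in(0,1]$, $\kappa_\eps\lesssim1$ on $[1,\infty)$ and $\int_0^1\kappa_\eps\sinh^2r\ud r\lesssim1$. The function $\kappa_1$ is bounded.
\end{lemma}

\begin{proof}
Fix $q$, and let $\partial_r$ be the unit radial field about $Q$. By \eqref{div}, $\nabla_q\cdot\Phi_\eps=2\beta m_\eps\coth^2r\,\partial_r$ as a vector field in $p$. The Euclidean divergence of a field $V/p^0$ is $1/p^0$ times the hyperbolic divergence of $V$. Hence
\[
\kappa_\eps=\frac{2\,\partial_r(m_\eps\cosh^2r)}{\sinh^2r}.
\]
The claims follow from $0\le\partial_rm_\eps\le\frac32m_\eps\coth s$, $m_\eps\le1$ and $m_1\lesssim r^3$.
\end{proof}

Let $|V|_P^2=\langle V,V\rangle+2\langle V,P\rangle^2$ be the squared Euclidean norm in the rest frame of $P$. Then $|\langle V,W\rangle|\le|V|_P|W|_P$ and $|V|_P\le e^r|V|_Q$. For $0\le\eta\le1$ define the symmetric kernel
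\[
\Omega_\eta(p,q)=\eta^2\Big(1+\frac{\beta\,\IN_{r\le6}}{r^2(r+\eta)}\Big).
\]

\begin{proposition}[Differences of $\Sigma$ and $\mathbf B$]\label{diff}
Let $p\ne q$, $\tilde p\ne\tilde q$ and $d(p,\tilde p)\le1$. Put $\eta=\max\{d(p,\tilde p),\min(d(q,\tilde q),1)\}$, and let a tilde denote evaluation at $(\tilde p,\tilde q)$. Then
\[
\eta\,|\mathbf B-\tilde{\mathbf B}|_P+\sum_k|\Sigma_k-\tilde\Sigma_k|_P^2\lesssim\Omega_\eta(p,q)+\Omega_\eta(\tilde p,\tilde q).
\]
\end{proposition}

\begin{proof}
Let $\Upsilon_j=\beta\cosh r\coth^jr$. Then $\Upsilon_j\lesssim1$ for $r\ge1$, and $\Upsilon_j\approx\beta r^{-j}$ for $r\le6$. Since $|Q-P|_P\lesssim\sinh r$,
\begin{equation}\label{triv}
|\Sigma_k|_P^2\le\Upsilon_1,\qquad|\mathbf B|_P\lesssim\Upsilon_2 .
\end{equation}
Now let $P$ and $Q$ move in $\HH$ with speeds at most one. Then $|\dot r|\le2$, $|\dot\beta|\le2\beta$ and $|\dot Q|_P\le e^r$. So $|\dot n|_P$ and the logarithmic derivatives of $a$ and $\rho$ are $O(\coth r)$. The derivative of $V_k$ in the direction $V_j$ is
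\[
\frac{\delta_{jk}(P+O)+p_kV_j}{1+p^0},\qquad O=(1,0,0,0).
\]
As $|O|_P\le\sqrt2\,p^0$, this gives $|\dot V_k|_P\lesssim1$. Therefore
\begin{equation}\label{lip}
|\dot\Sigma_k|_P^2+|\dot{\mathbf B}|_P\lesssim\Upsilon_3 .
\end{equation}
The norms attached to points within distance one of $P$ are uniformly equivalent. We distinguish three cases.

\emph{Case I: $\eta<1$ and $r\ge4\eta$.} Join $P$ to $\tilde P$ and $Q$ to $\tilde Q$ by geodesics. Along them the distance between the two points stays in $[r/2,r+2]$, and $\beta$ changes by a bounded factor. By \eqref{lip}, the left side is $\lesssim\eta^2\Upsilon_3(p,q)\lesssim\Omega_\eta(p,q)$.

\emph{Case II: $\eta<1$ and $r<4\eta$.} Then $\tilde r<6\eta$. At both pairs, $\eta\Upsilon_2+\Upsilon_1\lesssim\eta\beta r^{-2}\lesssim\Omega_\eta$, and \eqref{triv} gives the result.

\emph{Case III: $\eta=1$.} Use \eqref{triv} and $\Upsilon_1+\Upsilon_2\lesssim\Omega_1$.
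\end{proof}

\section{Estimates of the integrals}\label{s:int}

In this section $f$ is a probability density. Hardy's inequality applied to $\sqrt f$ gives
\begin{equation}\label{hardy}
\sup_p\int|p-q|^{-2}f(q)\ud q\le I(f).
\end{equation}

\begin{lemma}\label{int1}
For every $p\in\R^3$ and $\eta\in[0,1]$,
\begin{gather*}
\int|\Phi|f(q)\ud q\lesssim\gamma(f)(p^0)^{2/3},\qquad\int|B|f(q)\ud q\lesssim\gamma(f)p^0,\\
\int\Omega_\eta(p,q)f(q)\ud q\lesssim\gamma(f)\Psi(\eta^2).
\end{gather*}
\end{lemma}

\begin{proof}
On $\{r\le6\}$ we have $q^0\approx p^0$, so $f(q)\ud q\lesssim\gamma(f)(p^0)^2r^2\ud r\ud\omega$ there. Together with Lemma \ref{pw} this gives the second bound. The third follows from $\int_0^6(r+\eta)^{-1}\ud r\lesssim1-\log\eta$. For the first, splitting at $r=\delta\le1$ gives the bound $C(\delta^{-1}+\gamma(f)(p^0)^2\delta^2)$. Take $\delta=(p^0)^{-2/3}$.
\end{proof}

For the kernel $\Phi$ the next estimate is in \cite{ST}. We need it for the smaller kernel $\Phi_1$.

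\begin{lemma}[Ellipticity]\label{ell}
If $E(f)\le\mathcal E$ and $H(f)\le\mathcal H$, then $A_1[f]\ge c\,Id$ on $\R^3$, where $c=c(\mathcal E,\mathcal H)>0$.
\end{lemma}

\begin{proof}
Let $v=p/p^0$ and $|\zeta|=1$. The decomposition of $S$ from \cite{ST}, stated in \cite[Proposition 2.1]{SW}, says that
\[
\beta^2\,S\zeta\cdot\zeta=\pi_{v,\zeta}(q/q^0),\qquad\pi_{v,\zeta}(w)=|(v-w)\times\zeta|^2-((v\times w)\cdot\zeta)^2 .
\]
Since $m_1\Lambda\gtrsim\beta/(\rho+1)\ge\beta^2/2$, we have
\[
A_1[f]\zeta\cdot\zeta\gtrsim\int\pi_{v,\zeta}(q/q^0)f(q)\ud q .
\]
For $|v|\le1$ the polynomial $\pi_{v,\zeta}$ is nonnegative on the unit ball. It is not the zero polynomial: $\pi_{v,\zeta}(0)=|v\times\zeta|^2$, and if $v\times\zeta=0$ then $\pi_{v,\zeta}(w)=|w\times\zeta|^2$. Hence the last integral is positive for every probability density and all $|v|\le1$, $|\zeta|=1$.

The function $\pi_{v,\zeta}$ depends continuously on $(v,\zeta)$ in the supremum norm on the ball. By the Dunford--Pettis theorem, the admissible densities form a relatively weakly compact subset of $L^1$. So the infimum of the integral over $(v,\zeta,f)$ is positive.
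\end{proof}

\begin{lemma}\label{pot}
Let $\mathcal V=\nabla\cdot\Gamma_\eps[f]=\int\beta\kappa_\eps f(q)\ud q$. Then $0\le\mathcal V\le C+\mathcal V'$, where $\|\mathcal V'\|_{L^\sigma}\lesssim\|f/p^0\|_{L^\sigma}$ for $1\le\sigma\le\infty$, uniformly in $\eps$.
\end{lemma}

\begin{proof}
By Lemma \ref{mixed}, the region $r>1$ contributes at most $C$. The rest is the operator with kernel $\IN_{r\le1}\kappa_\eps/p^0$ applied to $f/q^0$. Since $p^0\approx q^0$ on its support, this kernel has bounded integrals in $p$ and in $q$. Apply Schur's test.
\end{proof}

\section{The main differential inequality}\label{s:fisher}

We use the following inequality of Guillen and Silvestre \cite{GS}; see \cite{Ji1} for this intrinsic form and for a better constant. If $u$ is a smooth even function on $\mathbb S^2$, then
\begin{equation}\label{sphere}
\int_{\mathbb S^2}\big(|\nabla_\omega^2u|^2+|\nabla_\omega u|^2\big)e^u\ud\omega\ge\frac{19}4\int_{\mathbb S^2}|\nabla_\omega u|^2e^u\ud\omega .
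\end{equation}

\begin{proof}[Proof of Proposition \ref{fisher}]
Fix a time and put
\[
G=f(p)f(q),\quad u=\log G,\quad\ell=\log a_\eps,\quad x=p^0,\quad y=q^0,\quad z=E_0^0 .
\]
Since $f$ is regular, it decays exponentially and all derivatives of $\log f$ are bounded. This justifies the differentiations and the integrations by parts below. We have $\ell=\log\alpha_\eps-\log(xy)$. From $\partial_s\rho=4\sinh s\cosh s$ we get
\begin{equation}\label{alpha}
|\partial_s\log\alpha_\eps|=\partial_s\rho\,\Big|\frac2{\rho+1}-\frac3{2(\rho+\eps)}-\frac1{2(\rho+2)}\Big|\le\frac3{\sinh s}+C .
\end{equation}

\smallskip\noindent\emph{Step 1. A formula for the derivative.}
Let $X$ range over the six fields $X_j^+/x$ and $X_j^-/y$. Define the tensor $g=\sum_XX\otimes X$, and write $g(\phi,\tilde\phi)=\sum_XX\phi\,X\tilde\phi$. By \eqref{basis}, on functions of $(p,q)$,
\[
g(\phi,\tilde\phi)=M(p)\nabla_p\phi\cdot\nabla_p\tilde\phi+M(q)\nabla_q\phi\cdot\nabla_q\tilde\phi .
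\]
With $\xi=\nabla\log f$, the first variation of $I_*$ is $I_*'(f)h=\int(2M\xi\cdot\nabla h-M\xi\cdot\xi\,h)$. Both marginals of $\mathcal L_\eps G$ equal $\mathcal C_\eps(f,f)$. Therefore
\begin{align*}
2I_*'(f)\,\mathcal C_\eps(f,f)&=\iint\big[2g(u,\mathcal L_\eps G)-g(u,u)\mathcal L_\eps G\big]\ud p\ud q\\
&=\iint\sum_X\Big[2G\,Xu\,X\Big(\frac{\mathcal L_\eps G}G\Big)+(Xu)^2\mathcal L_\eps G\Big]\ud p\ud q .
\end{align*}
For any two vector fields $J$ and $X$, with $Y=[J,X]$, one has the pointwise identity
\begin{multline}\label{bochner}
2G\,Xu\,X\Big(\frac{J^2G}G\Big)+(Xu)^2J^2G=2G\big[-(XJu)^2+(Yu)^2+Xu\,[J,Y]u\big]\\
+J\Big(G\big[2Xu\,(XJu-Yu)+(Xu)^2Ju\big]\Big).
\end{multline}
To check it, expand both sides using $J^2G/G=J^2u+(Ju)^2$, $JXu=XJu+Yu$ and $XJ^2u=J(XJu-Yu)+[J,Y]u$.

We now insert \eqref{lift}. When $X$ falls on $a_\eps$ we get $a_\eps$ times the extra term
\[
2Xu\,X\ell\,J_i^2G=J_i\big(2G\,J_iu\,Xu\,X\ell\big)-2G\,J_iu\,J_i(Xu\,X\ell).
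\]
The exact derivatives have average zero on each orbit. By \eqref{av},
\begin{equation}\label{deriv}
2I_*'(f)\,\mathcal C_\eps(f,f)=\iint\Av(G\mathcal R)\,a_\eps\ud p\ud q,
\end{equation}
where
\begin{multline}\label{R1}
\mathcal R=2\sum_{i,X}\Big[-(XJ_iu)^2+([J_i,X]u)^2+Xu\,[J_i,[J_i,X]]u\\
-J_iu\,\big(XJ_iu\,X\ell+[J_i,X]u\,X\ell+Xu\,J_iX\ell\big)\Big].
\end{multline}
Let $g_i'$ and $g_i''$ be the first and second Lie derivatives of $g$ along $J_i$. The same expression can be written as
\begin{multline}\label{R2}
\mathcal R=\sum_i\Big[-2g(J_iu,J_iu)-2J_iu\,g(J_iu,\ell)\Big]\\
+\sum_i\Big[g_i''(u,u)-2J_iu\,\big(g_i'(u,\ell)+g(u,J_i\ell)\big)\Big].
\end{multline}

\smallskip\noindent\emph{Step 2. The region $s\le s_0$.}
Here $s_0\le1$ is a small universal constant. Use the basis
\begin{gather*}
Z_0=\frac{\partial_s}z,\qquad Z_j=\frac{K_j}z\quad(j=1,2,3),\\
Z_4=\frac{J_2}{z\sinh s},\qquad Z_5=\frac{-J_1}{z\sinh s},\qquad Z_6=\frac{J_3}{z\sinh s}.
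\end{gather*}
Since $J_iz=J_is=0$, \eqref{comm} shows that $[J_i,\cdot]$ acts on this basis by a constant antisymmetric matrix. In particular $\sum_{m=0}^6Z_m\otimes Z_m$ has zero Lie derivative along $J_i$.

Put $w_j=E_j^0/z$. Then $|w|\le1$ and
\begin{equation}\label{w}
\begin{gathered}
x/z=\cosh s+w_3\sinh s,\qquad y/z=\cosh s-w_3\sinh s,\\
J_iw_j=\epsilon_{ijk}w_k,\qquad K_iw_j=\delta_{ij}-w_iw_j,\qquad K_i\log z=w_i .
\end{gathered}
\end{equation}
With $l=1,2$, the six fields $X$ are
\[
\frac z{2x}(Z_3+Z_0),\quad\frac z{2y}(Z_3-Z_0),\quad\frac z{2x}\Big(\frac{Z_l}{\cosh s}+Z_{l+3}\Big),\quad\frac z{2y}\Big(\frac{Z_l}{\cosh s}-Z_{l+3}\Big).
\]
It follows that
\begin{equation}\label{gexp}
g=\frac12\sum_{m=0}^6Z_m\otimes Z_m-\frac12Z_6\otimes Z_6+\sum_{m,n=0}^5h_{mn}Z_m\otimes Z_n,
\end{equation}
where each $h_{mn}$ is a smooth function of $(s,w_3)\in[0,1]\times[-1,1]$ that vanishes at $s=0$. Thus $h_{mn}$, $J_ih_{mn}$ and $J_i^2h_{mn}$ are $O(s)$. Next,
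\[
\ell=\log\alpha_\eps-2\log z-\log(\cosh^2s-w_3^2\sinh^2s),
\]
so \eqref{alpha} and \eqref{w} give
\begin{equation}\label{ell1}
z|Z_0\ell|\le\frac3{\sinh s}+C,\qquad z|Z_m\ell|\le C\ \ (m\ge1),\qquad z|Z_mJ_i\ell|\le C\ \ (m\ge0).
\end{equation}
Define nonnegative quantities $U$, $\theta$ and $\Theta_m$ by
\[
U^2=g(u,u),\qquad\theta^2=\frac{\sum_i(J_iu)^2}{z^2\sinh^2s},\qquad\Theta_m^2=\sum_i(Z_mJ_iu)^2 .
\]
Recall that $Z_6u=Z_6\ell=0$. For small $s_0$, \eqref{gexp} gives $|Z_mu|\lesssim U$ for all $m$. In particular $\theta\lesssim U$ and $|J_iu|\lesssim szU$.

Consider the second sum in \eqref{R2}. The first tensor in \eqref{gexp} contributes nothing to $g_i'$ or $g_i''$. The tensor $-\frac12Z_6\otimes Z_6$ contributes $0$ to $g_i'(u,\ell)$ and $-([J_i,Z_6]u)^2\le0$ to $g_i''(u,u)$. The Lie derivatives of the last tensor have coefficients $O(s)$ in our basis. By \eqref{ell1},
\[
g_i''(u,u)\le CsU^2,\qquad|g_i'(u,\ell)|+|g(u,J_i\ell)|\le CU/z .
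\]
So the second sum is at most $CsU^2$. By \eqref{gexp} and \eqref{ell1}, the first sum is at most
\[
-(1-Cs)\sum_{m\le5}\Theta_m^2+3\theta\Theta_0+Cs\,\theta\sum_{m\le5}\Theta_m .
\]
We apply Young's inequality to the last term and fix $s_0$ so small that the coefficient of $-\sum_{m\le5}\Theta_m^2$ is at least $9/10$. Since $3\theta\Theta_0-\frac9{10}\Theta_0^2\le\frac52\theta^2$, we obtain
\[
\mathcal R\le\tfrac52\theta^2-\tfrac9{10}(\Theta_4^2+\Theta_5^2)+CsU^2 .
\]

On an orbit, $z\sinh s$ is constant and $u$ is a function of $\omega=E_3$, which ranges over a unit sphere. This function is even, because $\omega\mapsto-\omega$ exchanges $p$ and $q$. The flows of linear combinations of $J_1$ and $J_2$ move $\omega$ along great circles, and $[J_1,J_2]u=J_3u=0$. Hence
\[
\theta^2=\frac{|\nabla_\omega u|^2}{z^2\sinh^2s},\qquad\Theta_4^2+\Theta_5^2=\frac{|\nabla^2_\omega u|^2}{z^2\sinh^2s}.
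\]
As $\frac9{10}\cdot\frac{15}4>\frac52$, the inequality \eqref{sphere} yields $\Av(G\mathcal R)\le C\Av(sU^2G)$. In this region $a_\eps s\lesssim\beta/\rho\le2|p-q|^{-2}$. By \eqref{av} and \eqref{hardy},
\begin{equation}\label{near}
\iint_{s\le s_0}\Av(G\mathcal R)\,a_\eps\ud p\ud q\le C\iint\frac{g(u,u)\,G}{|p-q|^2}\ud p\ud q\le C\,I(f)I_*(f).
\end{equation}

\smallskip\noindent\emph{Step 3. The region $s>s_0$.}
Let $N=|\nabla_pu|+|\nabla_qu|$ and $\lambda=\sqrt{xy}\ge1$. In this region $a_\eps\lesssim\lambda^{-2}$. By \eqref{size}, each of the numbers
\[
z,\quad\cosh s,\quad|E_3^0|,\quad\cosh s\,|E_l^0|,\quad\cosh s\,|\bar E_l|\qquad(l=1,2)
\]
is at most $\lambda$. Therefore
\[
|J_iu|+|K_1u|+|K_2u|\lesssim\lambda N,\qquad|J_ix|+|J_iX_j^+x|\lesssim\lambda,\qquad|J_i^2x|\le\lambda^2 .
\]
By \eqref{basis}, $|X_j^+u|\le xN$, $|X_j^-u|\le yN$ and $|X_j^+x|\le x$. Since $x+y=2z\cosh s$, this also gives
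\[
|K_3u|\le2\lambda N\cosh s\le2\lambda^2N .
\]
By \eqref{comm}, $[J_i,X_j^+]$ is a combination with bounded coefficients of $K_1$, $K_2$, $K_3/\cosh s$ and the $J_k$. The double commutator is such a combination of the $K_k$ and the $J_k$. Hence
\[
|[J_i,X_j^+]u|\lesssim\lambda N,\qquad|[J_i,[J_i,X_j^+]]u|\lesssim\lambda^2N .
\]
As $x\ge1$, we have $x|J_i(1/x)|\lesssim\lambda$ and $x|J_i^2(1/x)|\lesssim\lambda^2$. For $X=X_j^+/x$ the Leibniz rule now gives
\[
|Xu|\le N,\qquad|[J_i,X]u|\lesssim\lambda N,\qquad|[J_i,[J_i,X]]u|\lesssim\lambda^2N .
\]
Moreover
\[
X\ell=\frac{\delta_{j3}}{2x}\,\partial_s\log\alpha_\eps-\frac{X_j^+x}{x^2},\qquad\text{so}\qquad|X\ell|\lesssim1,\quad|J_iX\ell|\lesssim\lambda .
\]
The same bounds hold for $X=X_j^-/y$. In \eqref{R1} we use
\[
-(XJ_iu)^2-J_iu\,XJ_iu\,X\ell\le\tfrac14(J_iu)^2(X\ell)^2,
\]
and we find $\mathcal R\le C\lambda^2N^2$. By \eqref{av},
\begin{equation}\label{far}
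\iint_{s>s_0}\Av(G\mathcal R)\,a_\eps\ud p\ud q\le C\iint N^2G\ud p\ud q\le C\,I(f).
\end{equation}

\smallskip\noindent\emph{Step 4. The viscous term.}
Apply \eqref{bochner} on $\R^3$ with $f$ in place of $G$, with $J=\partial_i$ and with $X=\bar V_k\cdot\nabla/p^0$. Summing and integrating, we get
\[
I_*'(f)\Delta f=\int f\Big[-2\sum_iM\partial_i\xi\cdot\partial_i\xi+(\Delta M)\xi\cdot\xi\Big]\le C\,I(f),
\]
because $\Delta M$ is bounded. Together with \eqref{deriv}, \eqref{near} and \eqref{far}, this proves the proposition.
\end{proof}

\section{The main integral inequality}\label{s:coupling}

We first record a form of Osgood's lemma. Let $k\ge0$ be integrable, let $\psi$ be bounded and nonnegative, and let $\psi_0\in[0,1]$. Then
\begin{equation}\label{osgood}
\psi(t)\le\psi_0+\int_0^tk\,\Psi(\psi)\ \text{ for all }t\quad\Longrightarrow\quad\psi(t)\le e\,\psi_0^{\exp(-\int_0^tk)}.
\end{equation}
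For $\psi_0>0$ this follows by comparison with the solution of $\bar\psi'=k\Psi(\bar\psi)$, $\bar\psi(0)=\psi_0$, which is given by $1-\log\bar\psi=(1-\log\psi_0)\exp(-\int_0^tk)$. The case $\psi_0=0$ follows by letting $\psi_0\downarrow0$.

\begin{proof}[Proof of Proposition \ref{coupling}]
\emph{Step 1. It\^o's formula.}
By Lemma \ref{int1}, the diffusion matrices and drifts in \eqref{sde} are bounded on compact sets by multiples of $\gamma_t\in L^1(0,T)$. Let $(p_t,\tilde p_t)$ be any solution of \eqref{sde}. By It\^o's formula and \eqref{LP}, the four-vector $P_t$ has diffusion coefficients $\Sigma_k$ and drift $\int_0^1\mathbf B\ud\vartheta$, and similarly for $\tilde P_t$. Since $\rho(p,\tilde p)=\frac12\langle P-\tilde P,P-\tilde P\rangle$, the drift of $\rho(p_t,\tilde p_t)$ is
\[
\int_0^1\Big[\langle P-\tilde P,\mathbf B-\tilde{\mathbf B}\rangle+\frac12\sum_k\langle\Sigma_k-\tilde\Sigma_k,\Sigma_k-\tilde\Sigma_k\rangle\Big]\ud\vartheta .
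\]
Set
\[
\psi(t)=\mathbb E\,\chi(\rho(p_t,\tilde p_t)),\qquad\delta=\min(d(p_t,\tilde p_t),1),\qquad\delta_*=\min(d(q_t,\tilde q_t),1).
\]
We have $\chi''\le0$ and $0\le\chi'\le6$. Where $\chi'\ne0$ we have $d(p_t,\tilde p_t)<1$, so that $|P-\tilde P|_P\lesssim\delta$ and Proposition \ref{diff} applies. After localizing the martingale part we obtain
\begin{equation}\label{ito}
\psi(t)\le\psi(0)+C\int_0^t\mathbb E\int_0^1\sum_{\eta\in\{\delta,\delta_*\}}\big[\Omega_\eta(p_{t'},q_{t'})+\Omega_\eta(\tilde p_{t'},\tilde q_{t'})\big]\ud\vartheta\ud t' .
\end{equation}
In the terms with $\eta=\delta$ we integrate first in $\vartheta$. By Lemma \ref{int1} and the concavity of $\Psi$, they contribute at most $C\gamma_{t'}\mathbb E\Psi(\delta^2)\le C\gamma_{t'}\Psi(\psi(t'))$ at time $t'$.

\smallskip\noindent\emph{Step 2. Solving \eqref{sde}.}
Step 1 applies in particular to two solutions of the first equation with the same initial value, taking $\tilde F=F$ and $\tilde q=q$. Then $\delta_*=0$, and \eqref{osgood} gives $\psi=0$. So pathwise uniqueness holds.

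Next we use the superposition principle \cite[Theorem 2.5]{Tr}. It concerns a narrowly continuous curve of probability measures that solves $\partial_t\nu=\frac12\partial_{ij}(A^{ij}\nu)-\nabla\cdot(b\nu)$, with Borel coefficients, $A\ge0$ and $\int_0^T\!\int(|A|+|b|)\ud\nu_t\ud t<\infty$. It states that this curve is the family of time marginals of a solution of the associated martingale problem. By \eqref{integrable} and \eqref{wf} it applies to $F$, with coefficients $A[F_t]$ and $b[F_t]$. By martingale representation, the first equation in \eqref{sde} then has a weak solution with marginals $F_t$.

By the Yamada--Watanabe theorem, in the general form of \cite{Ku}, weak existence and pathwise uniqueness imply that this solution is an adapted function of the initial value and the noise. The same holds for the second equation. We may therefore solve both equations with the same noise, from a pair $(p_0,\tilde p_0)$ that is optimal for $\mathcal D(F_0,\tilde F_0)$ and independent of the noise. Then $p_t$ and $\tilde p_t$ have laws $F_t$ and $\tilde F_t$. Hence $\mathcal D(F_t,\tilde F_t)\le\psi(t)$, with equality at $t=0$.

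\smallskip\noindent\emph{Step 3. Conclusion.}
In the terms of \eqref{ito} with $\eta=\delta_*$ we take the expectation first. We use the symmetry of $\Omega_\eta$, Lemma \ref{int1} and Jensen's inequality. At time $t'$ these terms contribute at most
\[
C\gamma_{t'}\int_0^1\Psi(\delta_*^2)\ud\vartheta\le C\gamma_{t'}\Psi\big(\mathcal D(F_{t'},\tilde F_{t'})\big)\le C\gamma_{t'}\Psi(\psi(t')).\qedhere
\]
\end{proof}

\section{Uniform estimates for the regularized equation}\label{s:reg}

Let $F_0$ be as in Theorem \ref{main}(iii). By truncating, normalizing and mollifying $F_0$, choose probability densities $h^\eps\in C_c^\infty$ such that
\[
f_0^\eps=(1-\eps)h^\eps+\eps\,e^{-p^0}\Big/\!\int e^{-p^0}
\]
converges to $F_0$ in $L^1$. We can arrange that, for small $\eps$, $E(f_0^\eps)\le\mathcal E+1$, $H(f_0^\eps)\le\mathcal H+1$, and $\|f_0^\eps\|_{L^\sigma}\le2\|F_0\|_{L^\sigma}+1$ for every $\sigma$. In this section constants may depend on $\mathcal E$, $\mathcal H$ and the Lebesgue exponents. They do not depend on $\eps$ unless this is indicated.

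\begin{lemma}\label{exist}
Equation \eqref{reg} has a regular solution on $[0,1/\eps]$ with datum $f_0^\eps$.
\end{lemma}

\begin{proof}
By Lemma \ref{pw} and $m_\eps\le C_\eps\min(1,r^3)$, we have $|\Phi_\eps|+|B_\eps|\le C_\eps$. We also have $\rho+\eps\ge\eps\cosh r\ge\eps p^0/(2q^0)$, and the $p$-derivatives of $\rho$ are $O(q^0)$. So the explicit formulas give
\[
|\nabla_p^k\Phi_\eps|+|\nabla_p^kB_\eps|\le C_{k,\eps}(q^0)^{k+2}.
\]
Let $T=1/\eps$. Let $\mathcal K\subset C([0,T];L^1)$ be the closed convex set of curves of probability densities with $\sup_t\int e^{p^0/2}h_t\le R$, where $R$ will be chosen below. The maps $h\mapsto A_\eps[h]$ and $h\mapsto b_\eps[h]$ are bounded and continuous from $\mathcal K$ to $C([0,T];C_b^k)$ for every $k$. Consider the linear problem
\[
\partial_tf=\tfrac12\partial_{ij}(A^{ij}_\eps[h]f)-\nabla\cdot(b_\eps[h]f)+\eps\Delta f,\qquad f|_{t=0}=f_0^\eps .
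\]
For $v=e^{p^0}f$ this is a uniformly parabolic equation whose coefficients lie in every $C([0,T];C_b^k)$. The datum lies in every $C_b^k$ and has a positive lower bound. Linear Schauder theory \cite{DZ,Li} and the maximum principle give a unique bounded solution. It has a positive lower bound, and it is bounded in every $C^1([0,T];C^k_b)$, uniformly in $h\in\mathcal K$.

The mass of $f$ is conserved, and $\ddt\int e^{p^0/2}f\le C_\eps\int e^{p^0/2}f$ with $C_\eps$ independent of $R$. So for $R=e^{C_\eps T}\int e^{p^0/2}f_0^\eps$ the map $h\mapsto f$ sends $\mathcal K$ into itself. Its range is relatively compact by the uniform bounds on $v$. It is continuous, by this compactness and linear uniqueness. Schauder's fixed point theorem completes the proof.
\end{proof}

\begin{proposition}\label{unif}
For small $\eps$, the solution $f=f^\eps$ of Lemma \ref{exist} satisfies $E(f_t)\le\mathcal E+4$ and \eqref{bounds} for $0<t\le1/\eps$. Moreover
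\begin{equation}\label{intI}
\int_{t_1}^{t_2}I(f_t)\ud t\le C\qquad\text{if }0\le t_1\le t_2\le\min(t_1+1,1/\eps).
\end{equation}
Under the assumption of Theorem \ref{main}(iv), it also satisfies \eqref{bounds2} for $0<t\le1/\eps$.
\end{proposition}

\begin{proof}
\emph{Step 1. Energy and entropy.}
The collision term conserves energy by \eqref{LP}, and $\Delta p^0\le3$. So $E(f_t)\le\mathcal E+4$. With $\xi=\nabla\log f(p)$ and $\xi_*=\nabla\log f(q)$, the inequality $\Phi_\eps\ge\Phi_1$ gives
\begin{align*}
-\ddt H(f_t)&\ge\frac14\iint\Phi_1(\xi-\xi_*)\cdot(\xi-\xi_*)f(p)f(q)\\
&=\frac12\int A_1[f]\xi\cdot\xi\,f-\frac12\iint\beta\kappa_1f(p)f(q).
\end{align*}
The first line shows that $H(f_t)\le\mathcal H+1$. By Lemmas \ref{ell} and \ref{mixed}, the second line is at least $cI(f_t)-C$. Since $H(f)\ge-E(f)-\log\int e^{-p^0}$, we obtain \eqref{intI}.

\smallskip\noindent\emph{Step 2. Fisher information.}
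Let $\tau=\min(t,1)$. By \eqref{intI} there is $t_1\in[t-\tau,t]$ with $I_*(f_{t_1})\le I(f_{t_1})\le C/\tau$. Proposition \ref{fisher} and \eqref{intI} give
\[
1+I_*(f_t)\le\big(1+I_*(f_{t_1})\big)\exp\Big(C\int_{t_1}^tI(f_{t'})\ud t'\Big)\le C(1+t^{-1}).
\]
Sobolev's inequality for $\sqrt f/p^0$ gives $\int f^3(p^0)^{-6}\lesssim(1+I_*(f))^3$. By H\"older's inequality,
\[
\int(f/p^0)^{9/5}\le\Big(\int f^3(p^0)^{-6}\Big)^{2/5}E(f)^{3/5}.
\]
Hence
\begin{equation}\label{95}
\|f_t/p^0\|_{L^{9/5}}\le C(1+t^{-1})^{2/3}.
\end{equation}

\smallskip\noindent\emph{Step 3. An iteration of Nash--Moser--Alikakos type \cite{Al}.}
Let $3/2<\sigma<\infty$ and $\nu=2\sigma/(2\sigma-3)$. For $k\ge3/2$ put $h=f^{k/2}$. By \eqref{forms} and Lemma \ref{ell},
\begin{equation}\label{Lk0}
\ddt\|h\|_2^2+2c\|\nabla h\|_2^2\le\frac{k-1}2\int\mathcal Vh^2,
\end{equation}
with $c$ independent of $k$. By Lemma \ref{pot} and the Gagliardo--Nirenberg inequality,
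\[
\int\mathcal Vh^2\le C\|h\|_2^2+C\|f/p^0\|_\sigma\|h\|_2^{2-3/\sigma}\|\nabla h\|_2^{3/\sigma}.
\]
Young's inequality then gives
\begin{equation}\label{Lk}
\ddt\|h\|_2^2+c\|\nabla h\|_2^2\le Ck^\nu\big(1+\|f/p^0\|_\sigma\big)^\nu\|h\|_2^2 .
\end{equation}
Suppose that $(1+\|f/p^0\|_\sigma)^\nu\le1/\tau$ on an interval $[t_0,t_0+\tau]$. We claim that, for $k_0\ge1$,
\begin{equation}\label{moser}
\|f_{t_0+\tau}\|_\infty\le C\tau^{-3/(2k_0)}\sup_{[t_0,t_0+\tau]}\|f_t\|_{k_0}.
\end{equation}
Shift time so that $t_0=0$. Let $\theta_k=\frac32(k/k_0-1)$ and $Y_k=\sup_{t\le\tau}t^{\theta_k}\|f_t\|_k^k$. Nash's inequality implies $\varrho\|h\|_2^2-c\|\nabla h\|_2^2\le C\varrho^{5/2}\|h\|_1^2$ for all $\varrho>0$. For $k\ge2k_0$, \eqref{Lk} therefore gives
\begin{align*}
\ddt\big(t^{\theta_k+1}\|h\|_2^2\big)&\le t^{\theta_k+1}\Big(\frac{Ck^\nu}t\|h\|_2^2-c\|\nabla h\|_2^2\Big)\\
&\le Ck^{5\nu/2}t^{\theta_k-3/2}\|h\|_1^2\le Ck^{5\nu/2}Y_{k/2}^2,
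\end{align*}
because $\theta_k-\frac32=2\theta_{k/2}$. Thus $Y_k^{1/k}\le(Ck^{5\nu/2})^{1/k}Y_{k/2}^{2/k}$. Iterating over $k=2^jk_0$ proves \eqref{moser}, since the product of the constants converges.

\smallskip\noindent\emph{Step 4. The $L^\infty$ bounds.}
Take $\sigma=9/5$, so that $\nu=6$, and take $k_0=1$. By \eqref{95}, the estimate \eqref{moser} applies on $[t-\tau,t]\subset[t/2,t]$ with $\tau=c(1+t^{-1})^{-4}$. It gives $\|f_t\|_\infty\le C(1+t^{-6})$.

Now let $F_0\in L^\sigma$ with $3/2<\sigma<\infty$. By \eqref{Lk} with $k=\sigma$, the norm $\|f_t\|_\sigma$ is bounded on an interval $[0,t_*]$, with $t_*$ and the bound independent of $\eps$. After decreasing $t_*$, \eqref{moser} with $t_0=0$ and $k_0=\sigma$ gives \eqref{bounds2} on $(0,t_*]$. If $\sigma=\infty$, we integrate \eqref{Lk0} using Lemma \ref{pot} and let $k\to\infty$. This gives
\[
\|f_t\|_\infty\le\|f_0^\eps\|_\infty\exp\Big(C\int_0^t(1+\|f_{t'}\|_\infty)\ud t'\Big),
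\]
and again \eqref{bounds2} holds on some $(0,t_*]$. For $t\ge t_*$ it follows from \eqref{bounds}.
\end{proof}

\section{Proof of the main theorem}\label{s:main}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Combine Proposition \ref{coupling} with \eqref{osgood}.

\smallskip
(ii) Since $\mathcal D\le3\mathcal W_2^2$, \eqref{stab} gives $\sup_t\mathcal D(F_t^n,F_t)\to0$. On bounded sets $|p-\tilde p|^2$ is at most a constant times $\chi(\rho(p,\tilde p))$. So it suffices to show that $|p|^2$ is uniformly integrable with respect to all the measures $F_t^n$ and $F_t$.

Let $\phi\in C^2$ be convex, with $\phi'$ and $\phi''$ bounded. By \eqref{LP},
\[
L[\phi(p^0)]=a\,(q^0-p^0)\phi'(p^0)+\tfrac12\phi''(p^0)\,\Phi\nabla p^0\cdot\nabla p^0 .
\]
The first term becomes nonpositive when symmetrized in $(p,q)$. Let $\phi$ increase to $(\,\cdot-R)_+^2$, with $0\le\phi''\le2\cdot\IN_{(R,\infty)}$. Lemma \ref{int1} and the conservation of energy give
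\[
\int(p^0-R)_+^2F^n_t\le\int(p^0-R)_+^2F_0^n+CR^{-1/3}E(F_0^n)\int_0^T\gamma(F^n_{t'})\ud t',
\]
and likewise for $F$. Since $F_0^n\to F_0$ in $\mathcal W_2$, the right side tends to zero as $R\to\infty$, uniformly in $n$.

\smallskip
(iii) \emph{Compactness.} Let $f^\eps$ be as in Proposition \ref{unif}. By Lemma \ref{pw} and the antisymmetry of $B$,
\[
|L\varphi(p,q)+L\varphi(q,p)|\lesssim\|\varphi\|_{C^2_b}\big(1+p^0|p-q|^{-1}\big).
\]
By \eqref{hardy} and the Cauchy--Schwarz inequality,
\[
\Big|\ddt\int\varphi f^\eps_t\Big|\le C\|\varphi\|_{C_b^2}\big(1+I(f^\eps_t)^{1/2}\big).
\]
In view of \eqref{intI}, the functions $t\mapsto\int\varphi f_t^\eps$ are equicontinuous. The energy bound gives tightness. So along a subsequence $f_t^\eps\to F_t$ narrowly for every $t\ge0$, and $F$ is narrowly continuous with initial value $F_0$.

By lower semicontinuity and Fatou's lemma, $F$ inherits all the bounds of Proposition \ref{unif}. Then \eqref{integrable} follows from Lemma \ref{pw}, \eqref{hardy} and \eqref{intI}. Since $\Phi_1$ is bounded and continuous, we also have $A[F_t]\ge A_1[F_t]\ge c\,Id$.

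\emph{The equation.} Let $\varphi\in C_c^2$. Off the diagonal, $L\varphi$ is continuous and $m_\eps\to1$ locally uniformly. Also $|L\varphi|\le C_\varphi(1+|p-q|^{-2})$. For $t\ge t_0>0$ the densities are uniformly bounded, so the set $\{|p-q|\le\delta\}$ contributes $O(\delta)$ to the collision integrals, uniformly in $\eps$. We can thus pass to the limit in the weak form of \eqref{reg} between $t_0$ and $t$. Using \eqref{integrable}, we let $t_0\to0$ and then extend to $\varphi\in C_b^2$. Hence $F$ is a weak solution, and it conserves momentum and energy.

\emph{Regularity.} All statements here are local in $(0,\infty)\times\R^3$. By \eqref{bounds} and \eqref{intI}, $\nabla F\in L^2_{t,p}$. We claim that
\begin{equation}\label{boot}
F\in L^\infty_tW^{k,\infty}_p\quad\Longrightarrow\quad A[F],\ \Gamma[F]\in L^\infty_tC^{k,1/2}_p .
\end{equation}
Let $p$ range over a compact set, and split the integrals with a smooth cutoff in $\zeta=q-p$. For $|\zeta|\ge1$ we have $\rho\approx q^0$, and all $p$-derivatives of $\Phi$ and $\nabla_q\cdot\Phi$ are bounded uniformly in $q$. This part is smooth in $p$.

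For $|\zeta|\le2$, the functions $\rho(p,p+\zeta)\approx|\zeta|^2$ and $S(p,p+\zeta)$ are smooth and vanish to second order at $\zeta=0$. Hence
\[
|\nabla_p^j\nabla_\zeta^l[\Phi(p,p+\zeta)]|\le C_{j,l}|\zeta|^{-1-l}.
\]
We differentiate up to $k$ times in $p$ at fixed $\zeta$. The result is a sum of integral operators applied to bounded functions, with kernels that are $O(|p-q|^{-2})$ and have gradients $O(|p-q|^{-3})$. Such integrals are log-Lipschitz in $p$. This proves \eqref{boot}.

We now use the interior Schauder estimate for coefficients that are only measurable in time \cite{DZ,Li}. It concerns a bounded solution $v\in L^2_tH^1_p$ of $\partial_tv=\nabla\cdot(A\nabla v+\Gamma v+h)$, with $A$ uniformly elliptic and $A,\Gamma,h\in L^\infty_tC_p^{1/2}$. It gives $\nabla v\in L^\infty_tC_p^{1/2}$. We apply it to $F$, by \eqref{forms}, and then to difference quotients of the derivatives of $F$. The conclusion of \eqref{boot} thus yields $F\in L^\infty_tC_p^{k+1,1/2}$.

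By induction from $k=0$, all $p$-derivatives of $F$, $A[F]$ and $\Gamma[F]$ are locally bounded. Narrow continuity then makes them continuous in $t$. So $\partial_tF$ is continuous, and $F$ is classical for $t>0$.

\smallskip
(iv) The entropy of $F_0$ is bounded in terms of $\|F_0\|_{L^\sigma}$, so (iii) applies. The bound \eqref{bounds2} passes to the limit from Proposition \ref{unif}. Since $3/(2\sigma)<1$, it implies \eqref{U} for every $T$. Uniqueness follows from (i).
\end{proof}

\end{document}
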